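# The Bidirected Cut Relaxation for Steiner Forest Has Integrality Gap Below 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** Byrka, Grandoni and Traub showed that half-integral solutions of the bidirected cut relaxation for Steiner Forest can be rounded with a loss smaller than 2. They asked whether the integrality gap of the relaxation is smaller than 2. We prove that it is: every feasible solution can be rounded in polynomial time with loss at most $2-\delta_0$, for an absolute constant $\delta_0>0$.

## 1. Introduction

In Steiner Forest we are given a graph $G=(V,E)$ with costs $c\ge0$ and a set $\mathcal P$ of vertex pairs, whose ends are called *terminals*. We seek a cheapest edge set connecting every pair. After replacing each edge by two opposite arcs, the relaxation Forest-BCR is

$$\min\ c(x)=\sum_{r\in V}\sum_e c(e)x^r_e\quad\text{s.t.}\quad \sum_r z^r_P=1,\quad x^r(\delta^+(S))\ge z^r_P\ \ (r\notin S,\ S\cap P\neq\emptyset),\quad x,z\ge0 .$$

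**Previous results.** Byrka, Grandoni and Traub [1] round half-integral solutions with loss $16/9$, and Alimi [2] improved this to $8/5$. For general solutions the best known upper bound was 2, inherited from the undirected relaxation [3, 4]. The best lower bound is $3/2$ [1].

For Steiner Tree instances the gap is at most $1.898$, by Paschmanns and Traub [5], improving on [6]. For Steiner Forest, approximation ratios below 2 were obtained by Ahmadi et al. [7] and by Gupta and Traub [8], who achieve $1.994$. Those guarantees are relative to the integral optimum. As noted in [5], no polynomial-time solvable LP relaxation of Steiner Forest was known to have gap below 2.

**New result.** We remove the half-integrality hypothesis and answer the question of [1].

**Theorem 1.** *There is an absolute constant $\delta_0>0$ such that, given any rational feasible solution $(x,z)$ of Forest-BCR, one can compute in polynomial time a Steiner forest of cost at most $(2-\delta_0)c(x)$. In particular, the integrality gap is at most $2-\delta_0$.*

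The constant is very small and we do not optimize it. On half-integral inputs, $8/5$ remains the better factor.

**Method.** We grow moats [3, 4] for a limited time. If the LP pays noticeably more than the total growth, or if many small trees are profitable, we gain, contract the moats and recurse. Otherwise we show that almost all terminals split into groups of size at most three that are cheap to connect. We buy these groups and recurse *without* contracting the late moats. The flow of the satisfied pairs cannot be deleted, because other pairs may use it. We cancel its cost with vertex potentials instead.

Contracting profitable small trees goes back to Zelikovsky [9] and is used for the tree relaxation in [5, 6]. Growing satisfied moats further, and connecting self-contained pairs and triples directly, are ideas from [7, 8]. Our "leaders" resemble the ranking of terminals in [10]. The proof below is self-contained.

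## 2. The inductive statement

We call the index $r$ a *colour*. By max-flow min-cut, each end of $P$ can send $z_P^r$ units of flow to $r$ within the capacities $x^r$. We decompose flows into simple paths and speak of the *mass* of a set of paths. From now on an *arc* is an arc of the bidirected graph, while an *edge* is any pair of vertices. For an arc $e=(p,q)$ and a function $f$, write $\Delta f=f(q)-f(p)$.

Fix $(x,z)$. A **state** consists of:

- a pseudometric $d$ on $V$;
- a subset of the pairs, each at positive distance;
- a number $F>0$ with $d(e)\le F$ for every arc;
- potentials $\pi^r:V\to[0,F]$.

The price of an arc in colour $r$ is
$$\kappa^r(e)=(d(e)+\Delta\pi^r)^++(\Delta\pi^r)^+=\max\{0,\ d(e)+\Delta\pi^r,\ d(e)+2\Delta\pi^r\}.$$
The *cost* of an arc set is the sum of $x^r_e\kappa^r(e)$ over its arcs and all colours. Let $\mathrm{COST}$ be the cost of all arcs. Let $\mathrm{OPT}(d)$ be the least $d$-length of an edge set connecting the pairs. Let $N$ be the number of terminals, counting terminals at distance zero once. We omit the superscript $r$ when it is clear.

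**Theorem 2.** *There is an absolute $\delta>0$ such that every state satisfies*
$$\mathrm{OPT}(d)\le(2-\delta)\,\mathrm{COST}+2000\,FN .$$

This gives the bound of Theorem 1 with $\delta_0=\delta/2$, as follows. If $c(x)=0$, take the support of $x$. Otherwise cap all costs at $3c(x)$ and make $G$ connected with edges of that cost. A solution cheaper than $2c(x)$ uses no such edge. Put $F=\delta c(x)/(4000|V|)$ and subdivide the edges into pieces of length at most $F$. Apply Theorem 2 to the shortest-path metric with $\pi=0$. The running time is discussed in Section 7.

We prove Theorem 2 by induction on $N$, the case $N=0$ being trivial.

**Constants.** Put $\varepsilon=10^{-7}$ and fix $\sigma>0$ with $(4\sigma)^\varepsilon\le10^{-3}$. Let $\beta$ and $\gamma/\sigma$ be sufficiently small positive constants. Finally choose $\zeta>0$ sufficiently small in terms of these, and put $\delta=\zeta^3$. Constants in $O(\cdot)$ do not depend on any of these parameters. The notation $o(1)$ refers to $\zeta\to0$ with the others fixed, uniformly over all states.

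## 3. Moats

### 3.1 The process

At each time the *moats* partition $V$. Initially they are the classes of vertices at distance zero. The *load* of an edge grows at a rate equal to the number of active moats containing exactly one of its ends. When the load reaches the length of the edge, the moats of its ends merge.

A moat is *separating* if it contains exactly one end of some pair. Separating moats are active, and moats without terminals are inactive.

When a merge creates a new set of terminals that separates no pair, its moat stays active in *rounds* of duration $200F$. Absorbing non-terminals does not interrupt a round. Merging with other terminals aborts it, and merges take precedence in ties.

For a completed round, let $g(q)\in[0,200F]$ be the time that $q$ spent in the moat during the round. The *core* of the round consists of the arcs with $3F\le g\le197F$ at both ends. If the core costs at least $220F$, another round starts. Otherwise the moat is *dead*: it is inactive until it is merged.

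A vertex with $0<g<200F$ joins an active moat for the first time in that round. Hence the cores are disjoint and the process is finite.

Let $n(t)$ be the number of separating moats after the merges at time $t$. It is nonincreasing. Put $Y(t)=\int_0^tn$. Take the first $t>0$ with $t\,n(t)\le\varepsilon Y(t)$, and rescale $d,\pi,F$ so that this time is $1/2$. **Stop the process at time 1**, and put $Y=Y(1)$. Since $Y(t)/t^\varepsilon$ is nondecreasing on $(0,1/2]$,
$$Y\le N,\qquad n(1/2)\le2\varepsilon Y,\qquad Y(2\sigma)\le10^{-3}Y. \tag{1}$$
Let $Y'$ be the total growth of non-separating moats. Let $d_t$ be the shortest-path pseudometric for the edge lengths "$d$ minus load at time $t$". The moats at time $t$ have $d_t$-diameter zero.

For an edge set $K$, the *blocks* at time $t$ are obtained by merging the moats along $K$. Let $b_K(t)$ be the number of blocks that contain an active moat.

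**Lemma 3.** *For $T\le1$,* $\ \mathrm{OPT}(d)\le \mathrm{OPT}(d_T)+d(K)+2\int_0^Tb_K(t)\,dt$.

*Proof.* List the edges that caused merges up to time $T$, in order. Append the edges of shortest paths realizing an optimal solution for $d_T$. Starting from $K$, keep a listed edge if it joins two components. Then delete kept edges as long as all pairs stay connected.

The remaining kept edges have length at most $\mathrm{OPT}(d_T)$ plus their load. At time $t$, those that come after the merges made so far form a forest on the blocks, and no others cross a moat. A block without an active moat separates no pair, so by minimality it is not a leaf. The other blocks therefore have total degree at most $2b_K(t)$. This bounds the rate at which the load grows. ∎

### 3.2 The moat tree and its cuts

We build a metric tree $\mathcal T$. Each set $S$ that is an active moat for a positive time contributes a segment. Its points are the pairs $(S,t)$, with time increasing upwards. Attach the top of this segment to the bottom of the segment of the next larger such set, or to a top point $\top$ if there is none. Place each vertex at the bottom of the segment of the smallest such set containing it, or at $\top$ if there is none.

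We ignore the finitely many endpoints of segments. The vertices below a point $(S,t)$ are exactly those of $S$. Write $[p,q]$ for a path in $\mathcal T$, $|\cdot|$ for length, and $\rho(p,q)=|[p,q]|$. Then $\rho(p,q)$ is the final load of $pq$, so $\rho\le d$. Put $h(q)=\rho(q,\top)\le1$.

An arc is *interior* if $h\ge2F$ at both ends. Let $B_r$ be the cost of the interior arcs in colour $r$, and $B=\sum_rB_r$.

**Lemma 4 (contraction).** *There is a state with pseudometric $d_1$, the same $F$, all pairs at positive $d_1$-distance, at most $N/2$ terminals, and cost at most $\mathrm{COST}-B$.*

*Proof.* At most $n(1)\le N/2$ terminals remain. Put $\pi'=(\pi-h/2)^+$, let $\kappa'$ be the new price, and consider an arc $e=(p,q)$.

If $p,q$ lie in the same final moat, then $d_1(e)=0$ and $\kappa'\le(2\Delta\pi-\Delta h)^+\le\kappa$. Otherwise $d_1(e)\le d(e)-h(p)-h(q)$ and $\Delta\pi'\le\Delta\pi+h(p)/2$, so again $\kappa'\le\kappa$.

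An interior arc is of the first kind because $d(e)\le F$. It has $\pi'=0$ at both ends, so $\kappa'=0$. ∎

For a colour $r$, let $R(q)$ be the path $[q,r]$ with its initial part of length $\pi^r(q)$ removed (just the point $r$ if the path is shorter). For an arc $e=(p,q)$,
$$|R(p)\setminus R(q)|\le(d(e)+\Delta\pi)^+,\qquad |R(p)\,\triangle\, R(q)|\le d(e)+|\Delta\pi|. \tag{2}$$
The first bound holds because its left side equals
$$\max\{0,\ |R(p)|-|[p,r]\cap[q,r]|,\ |R(p)|-|R(q)|\}.$$
The second holds because moving two points of a tree equally far towards $r$ does not increase their distance.

We say that $e$ **passes** the points of $R(p)\setminus R(q)$. By (2), these points lie within $2F$ of $p$. Let $m^r(s)$ be the $x^r$-capacity of the arcs passing $s$, and put $m(s)=\sum_rm^r(s)$. Let $z^r(s)$ be the largest $z^r_P$ over the pairs separated by the moat of $s$, or 0 if there is none.

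Every terminal is in an active moat for the first $200F$ time units. It is therefore at distance more than $F$ from each point $s$ of time more than $F$. If such an $s$ lies between a terminal $a$ and $r$, then $s\in R(a)$ and $s\notin R(r)$. So every directed $a$–$r$ path has an arc passing $s$. Hence
$$m^r(s)\ge z^r(s)\qquad\text{if }\mathrm{time}(s)>F. \tag{3}$$
In particular $m(s)\ge1$ if the moat of $s$ is also separating.

Let $\mathcal T^\circ$ be the set of points at distance at least $10F$ from $\top$. Only interior arcs pass these points, so (2) gives
$$\int_{\mathcal T^\circ}m^r\le B_r. \tag{4}$$
Let $U_0$ consist of the points of $\mathcal T^\circ$ with a separating moat and time more than $F$. Since $\mathcal T$ is a union of $N$ paths from terminals to $\top$, we have $|U_0|\ge Y-11FN$.

A round corresponds to a path of $\mathcal T$ without inner branch points. So core arcs are interior and pass no point of $U_0$. At most $N$ non-separating terminal sets arise. For each of them, every round but the last has a core of cost at least $220F$. Therefore
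$$B\ \ge\ |U_0|+1.1(Y'-200FN)\ \ge\ Y+1.1Y'-231FN. \tag{5}$$

## 4. The contraction case

A *small tree* is a connected set $H$ of at most four edges. Put $Z(H)=\bigcup_{pq\in H}[p,q]$, so that $|Z(H)|\le5$. Start with $U=U_0$. As long as some small tree satisfies
$$2|U\cap Z(H)|-2|\mathrm{time}(U\cap Z(H))|-d(H)\ \ge\ \zeta, \tag{6}$$
select it and remove $Z(H)$ from $U$. Let $k$ be the number of selected trees. From now on $U$ denotes the final set.

Suppose $U\cap Z(H)$ has $\ell\ge1$ points of time $t$ when $H$ is selected. These are active moats that meet $H$ and are crossed by no previously selected edge. Each is a block by itself, so adding $H$ lowers $b_K(t)$ by at least $\ell-1$. Lemma 3 and (6) thus give
$$\mathrm{OPT}(d)\le \mathrm{OPT}(d_1)+2(Y+Y')-k\zeta .$$
By Lemma 4 and induction, Theorem 2 holds for our state whenever
$$2(B-Y-Y')+k\zeta+1000FN\ \ge\ \delta B. \tag{7}$$

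**Assume from now on that (7) fails.** By (5), its left side is at least $0.2Y'+k\zeta+538FN$. It follows that $Y'$, $k\zeta$, $FN$ and $|B-Y|$ are all $O(\zeta^3)Y$. Since $Y\le N$, also $F=O(\zeta^3)$.

Define the *excess* of colour $r$ as $X_r=B_r-\int_Uz^r(s)\,ds\ge0$, and put $\eta_r=X_r/\zeta$. Then
$$\sum_rX_r\le B-|U|=O(\zeta^2)Y,\qquad \sum_r\eta_r=o(Y). \tag{8}$$

## 5. The refund case

Fix a colour and put $\Psi(q)=|U\cap R(q)|\in[0,2]$. For an interior arc $e=(p,q)$, let $\ell(e)=|U\cap(R(p)\setminus R(q))|$. Its **waste** is $\xi(e)=\kappa(e)-\ell(e)\ge0$. By (3),
$$\sum_{e\text{ interior}}x_e^r\,\xi(e)\le X_r. \tag{9}$$
By (2), $\Delta\Psi\le d(e)+|\Delta\pi|-2\ell(e)$. Consequently
$$d(e)+\Delta\Psi+3\Delta\pi\ \le\ 2\big(d(e)+\Delta\pi+(\Delta\pi)^+-\ell(e)\big)\ \le\ 2\xi(e). \tag{10}$$

**Lemma 5 (refund).** *There are potentials with values in $[0,3]$ for which the total cost, under $d$ or any smaller pseudometric, is at most $\mathrm{COST}-(1-o(1))Y$.*

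*Proof.* Put $\pi_0=(\pi-(5F-h)^+)^+$ and $\hat\pi=\pi+2\pi_0+\Psi\le3F+2\le3$. Let $\hat\kappa$ be the new price.

If $h\ge5F$ at both ends of $e$, then $\pi_0=\pi$ there. By (10), $\hat\kappa\le2(d(e)+\Delta\hat\pi)^+\le4\xi$.

Otherwise $h<6F$ at both ends. Then neither $e$ nor its reverse passes a point of $U$, so $\Delta\Psi=0$. If $e$ is interior, then $\xi=\kappa$ and $\Delta\pi_0\le(d(e)+\Delta\pi)^+\le\kappa$, so $\hat\kappa\le5\xi$. If $e$ is not interior, then $\pi_0=0$ at both ends and $\hat\kappa=\kappa$.

By (9), the new cost is at most $\mathrm{COST}-B+5\sum_rX_r$. Prices are monotone in $d$, so the lemma follows from (8). ∎

**Proposition 6.** *There are a time $T\le2\sigma$ and an edge set $K$ with $d(K)\le1.95Y$ such that the following holds. After contracting $K$ and the moats at time $T$, the pairs that remain unconnected have at most $7\varepsilon Y$ distinct ends.*

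This proposition completes the induction. The contracted pseudometric and the potentials of Lemma 5 form a state with parameter $3$ in place of $F$, and with at most $7\varepsilon Y<N$ terminals. Apply Lemma 3 with the empty edge set, buy $K$, and use induction:
$$\mathrm{OPT}(d)\le2(Y(T)+Y')+1.95Y+(2-\delta)\big(\mathrm{COST}-(1-o(1))Y\big)+42000\,\varepsilon Y .$$
By (1), the right side is at most $(2-\delta)\mathrm{COST}-(0.04-o(1))Y$. This proves Theorem 2.

## 6. Proof of Proposition 6

### 6.1 Good paths

A directed path is **good** in colour $r$ if its arcs are interior and have total waste at most $\zeta$. Subpaths of good paths are good. Sum (10) along a good path from $p$ to $q$. Using $\Psi(q)\ge|U\cap[q,r]|-F$ and $4F\le\zeta$, we get
$$\rho(p,q)\le d(p,q)\le|U\cap[p,q]\cap[p,r]|+3\zeta. \tag{11}$$
In particular, all of $[p,q]$ except a set of length $3\zeta$ lies in $U\cap[p,r]$.

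**Lemma 7.** *Take at most four good paths whose endpoint pairs $p_iq_i$ form a connected graph. Let $Z=\bigcup_i[p_i,q_i]$, and let $\mu(s)$ count the indices $i$ with $s\in[p_i,q_i]$. Then*
$$\int_Z(2-\mu)\le2|\mathrm{time}(Z)|+O(\zeta).$$

*Proof.* By (11), the edges $p_iq_i$ have total length at most $\int_{U\cap Z}\mu+12\zeta$, and $|Z\setminus U|\le12\zeta$. Now use that no small tree satisfies (6). ∎

### 6.2 Leaders, nodes and gates

Let $\tau_P$ be the time at which the ends of $P$ merge, or $\infty$ if they do not. For each terminal $v$, choose a pair $P_v\ni v$ with the largest $\tau_P$, and put $z_v^r=z^r_{P_v}$. Order the terminals by $\tau_{P_v}$, breaking ties consistently.

The **leader** of a separating moat is its highest terminal. A moat led by $v$ separates $P_v$. A leader at one time is a leader at all earlier times.

Choose $t_0$ uniformly in $[0,\gamma)$. The *grid times* are $t_i=t_0+i\gamma$ for $1\le i\le J$, where $t_J$ is the first one that is at least $1/2$. Let $T=t_{j_0}$ be the first one that is at least $\sigma$. Let $L$ be the set of leaders at time $T$, so $|L|\le Y/\sigma$.

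For $v\in L$, let $\hat m^r(v)$ be the maximum of $m^r(s)$ over the moats $s$ led by $v$ at grid times. Put $\hat m(v)=\sum_r\hat m^r(v)$. By (3), $\hat m^r(v)\ge z_v^r$.

For $j_0\le j<J$, a **node of level $j$** is a moat $C$ at time $t_{j+1}$ that contains a leader of time $t_j$. These leaders are its **sources**. Let $\mathcal T_C$ be the subtree formed by the moats inside $C$ up to time $t_{j+1}$. A node is either dead or active. If it is active, it corresponds to a point $s_C$. It is *unsafe* if it is active and $\rho(s_C,\top)<\sqrt\zeta$, and *safe* otherwise.

A given terminal lies in an unsafe node with probability at most $\sqrt\zeta/\gamma$. By (3) and (4), $\int_{\mathcal T^\circ}(m-1)^+\le B-|U|$. The points of safe active nodes lie in $\mathcal T^\circ$. So do the separating moats at grid times, since their growth continues through a complete round or until time 1. By (8) and Markov's inequality, we can fix $t_0$ such that no event occurs at a grid time, only $o(Y)$ members of $L$ lie in unsafe nodes, and
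$$\sum_{v\in L}(\hat m(v)-1)=o(Y),\qquad\sum_{C\text{ safe, active}}(m(s_C)-1)^+=o(Y). \tag{12}$$

**Lemma 8 (gates).** *Let $C$ be a safe node of level $j$. Each colour $r$ can be declared* local *or* non-local, *and given arc sets $\mathrm{Out}$ and $\mathrm{In}$, such that:*

- **(a)** *If $r$ is non-local, every path from a terminal of $C$ to $r$ meets $\mathrm{Out}$.*
- **(b)** *If $r$ is local, then $r\in C$. Every path to $r$ from a terminal outside $C$, or from the head of an arc of $\mathrm{Out}$, meets $\mathrm{In}$.*
- **(c)** *If $r\in C$ and $r$ lies in an active moat at some time at most $t_j$, then $r$ is local.*
- **(d)** *Tails of arcs of $\mathrm{Out}$ are within $\rho$-distance $t_j+2\gamma$ of every terminal of $C$.*
- **(e)** *If a good path from a terminal of $C$ avoids $\mathrm{Out}$, its end $q$ is within $3\zeta$ of $\mathcal T_C$, and all arcs leaving $q$ are interior.*
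- **(f)** *Put $\alpha^r(C)=x^r(\mathrm{Out})+x^r(\mathrm{In})$. Then $\sum_r\alpha^r(C)$ equals $m(s_C)$ if $C$ is active, and is at most $1.2$ if $C$ is dead.*

*Proof.* Suppose $C$ is active. Call $r$ local if $r\in C$. The arcs passing $s_C$ form $\mathrm{In}$ for local $r$ and $\mathrm{Out}$ for non-local $r$. The other set is empty. Only (e) needs comment. For non-local $r$, the path preserves the property $s_C\in R(q)$, so $q\in C$. For local $r$, apply (11). In both cases safety gives $h(q)\ge3F$.

Suppose $C$ is dead, and let $g$ belong to its last round. This round starts after $t_j$. We have $|\Delta g|\le d(e)$. Moreover $g=200F$ on the terminals of $C$, and $g=0$ outside $C$. For
$$\theta\in[4F,193F]\setminus\big(g(r)-3F,\ g(r)\big),$$
let $\mathrm{Out}$ be the arcs leaving $\{g-\pi>\theta\}$, and let $\mathrm{In}$ be the arcs entering $\{g+\pi\ge\theta+3F\}$. All these arcs lie in the core.

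An arc lies in $\mathrm{Out}$ for a set of $\theta$ of measure at most $(\Delta\pi-\Delta g)^+$. It lies in $\mathrm{In}$ for measure at most $(\Delta\pi+\Delta g)^+$. These two numbers sum to at most $\kappa(e)$. The admissible $\theta$ have measure at least $186F$. Choosing the best $\theta$ for each colour gives $\sum_r\alpha^r(C)\le220/186<1.2$.

Call $r$ non-local if $g(r)\le\theta$, and local if $g(r)\ge\theta+3F$. Then (a) is immediate. The head of an arc of $\mathrm{Out}$ has $g+\pi\le\theta+2F$, which gives (b). In (c) we have $g(r)=200F$. The tails in (d) lie on the path of $\mathcal T$ belonging to the last round. In (e) we have $h(q)\ge g(q)>4F$, and so $q\in C$. ∎

Given $C$ and $r$, write
$$\alpha^+=x^r(\mathrm{Out}),\qquad\alpha^-=x^r(\mathrm{In}),\qquad\alpha^0=\min\{\alpha^+,\alpha^-\}.$$
Put $\eta^r(C)=\eta_r$ if $r$ is local, and $\eta^r(C)=0$ otherwise. A colour is local for at most one node per level, so $\sum_{C,r}\eta^r(C)=o(Y)$.

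A path from a terminal of $C$ to $r$ **exits** if it meets $\mathrm{Out}$ and is good up to the tail of its first such arc, its *exit arc*. It is **direct** if it is good and avoids $\mathrm{Out}$. By (e), any other path has an initial part of interior arcs with waste above $\zeta$. So by (b) and (9), for local $r$ and a flow of value $\phi$ from a terminal of $C$,
$$\text{exiting mass}\le\alpha^0,\qquad \text{direct mass}\ge\phi-\text{exiting mass}-\eta_r. \tag{13}$$

### 6.3 One colour at one level

Fix a level $j$ and a colour $r$, and put $t=t_j$. Let $\lambda(q)$ be the amount of time before $t$ that $q$ spends in active moats. Call $r$ **shallow** if $\lambda(r)\le0.9t$, and **deep** otherwise.

If $r$ is deep, (3) and (4) give a point $s^*$, at distance between $0.3t$ and $0.4t$ above $r$, with
$$m^r(s^*)-z^r(s^*)\le X_r/(0.1t)\le\eta_r. \tag{14}$$
Its time is between $0.3t$ and $0.5t$. Let $D$ be the set of arcs passing $s^*$.

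A terminal is *inner* if it lies in the moat of $s^*$, and *outer* otherwise. At most one source of this level is inner. Every path from an outer terminal to $r$ meets $D$.

If the moat of $s^*$ is separating, choose a pair $P^*$ attaining $z^r(s^*)$. A source is *tied* if, at some grid time at most $t$, it leads a moat separating $P^*$. Its moat at time $t$ then contains an end of $P^*$, so at most two sources are tied.

**Lemma 9.** *Consider good paths that start at sources of safe nodes of this level and avoid the set $\mathrm{Out}$ of their node. If $r$ is deep, require also that those from outer sources avoid $D$. Then no vertex $q$ is reached by such paths from three different sources.*

*Proof.* Suppose otherwise, and apply Lemma 7 to the three paths. By Lemma 8(e), the points of $Z$ with time above $t$ have length $O(\gamma)$.

At each time before $t$, the three sources lie in distinct active moats. The sum of $2-\mu$ over the points of $Z$ of that time is 2 if $q$ lies in an active moat, and 3 otherwise. Lemma 7 therefore gives $\lambda(q)\ge t-O(\gamma)$.

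Let $\Lambda$ be the set of points of time below $t$ whose moats contain $q$, so $|\Lambda|=\lambda(q)$. At least two of the sources lie in none of these moats. Choose such a source $a$, outer if $r$ is deep. Then $\Lambda\subseteq[a,q]$. By (11), all but $3\zeta$ of $\Lambda$ consists of moats containing $r$.

If $r$ is shallow, this gives $\lambda(q)\le0.9t+3\zeta$. If $r$ is deep, the path from $a$ avoids $D$, so $q$ is outside the moat of $s^*$. The moats containing both $q$ and $r$ then lie above $s^*$, and $\lambda(q)\le0.7t+3\zeta$. Both bounds are contradictions, since $t\ge\sigma\gg\gamma$. ∎

**Lemma 10.** *Let $r$ be deep and let $q$ be the tail of an arc of $D$. Suppose there are good paths from outer terminals $a,b$ to $q$, and from $q$ to $r$. If $a,b,r$ share a moat at time $t^*$, then*
$$\rho(a,b)\le2t^*-0.3t+O(\zeta).$$

*Proof.* The vertex $q$ is within $2F$ of $s^*$. So in Lemma 7 we have $\int_Z(2-\mu)\ge\rho(a,b)+\rho(s^*,r)-O(F)$ and $|\mathrm{time}(Z)|\le t^*+O(F)$. ∎

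**Lemma 11.** *Let $r$ be deep, and local for a safe node $C$.*

- **(i)** *Direct paths from two different outer sources of $C$ share no arc of $D$.*
- **(ii)** *If a source $a$ is tied, then $x^r(D)\le\hat m^r(a)+\eta_r$.*
- **(iii)** *The arcs of $D$ whose tails are reached by good paths from untied outer sources of $C$ have capacity at most $\alpha^-+2\eta_r$. More precisely, either their capacity is at most $\alpha^0+2\eta_r$, or $x^r(D)\le\alpha^-+\eta_r$.*

*Proof.* Part (i) is Lemma 10 with $\rho(a,b)\ge2t$ and $t^*=t+\gamma$. Part (ii) follows from (3) and (14).

For (iii), if $P^*$ does not exist then $x^r(D)\le\eta_r$. Otherwise let $b$ be its outer end. If $b\notin C$, then $z^r(s^*)\le\alpha^-$ by Lemma 8(b), and the second alternative holds.

Let $b\in C$. By (13) and (14), the arcs of $D$ that lie on no direct path from $b$ have capacity at most $\alpha^0+2\eta_r$. It remains to show that the hypotheses of Lemma 10 cannot hold for $b$ and an untied outer source $a$ of $C$.

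Let $t'$ be the smaller of $t$ and the time at which $a$ and $b$ merge. Before $t'$, the moat of $a$ is active. The moat of $b$ is active before $\tau_{P^*}$ and contains $r$ from then on. As $r$ is deep, $\rho(a,b)\ge2t'-0.1t$.

If $t'=t$, then $a,b,r$ share a moat at time $t+\gamma$. If $t'<t$, consider the moat of $a$ at the first grid time that is at least $t'$. It contains $b$, and it does not separate $P^*$ because $a$ is untied. So it contains $r$. In both cases we may take $t^*\le t'+2\gamma$, which contradicts Lemma 10. ∎

For each source $a$ of a safe node, fix a flow of value $z^r_a$ from $a$ to $r$. Truncate each of its paths just after the first arc, if any, that

1. lies in the set $\mathrm{Out}$ of the node, or
2. lies in $D$, in case $r$ is deep and $a$ is outer, or
3. brings the waste above $\zeta$.

The path *fails* if only the third condition applies to that arc.

By Lemma 9, each arc lies on truncated paths of at most two sources. So by (9), the failing mass at this level and in this colour is at most $2\eta_r$.

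If $r$ is non-local for $C$, every non-failing path from a source of $C$ exits. To see this, we need only exclude condition 2. If $r$ is deep, then $r\notin C$ by Lemma 8(c). So $s^*$ is at distance at least $0.5t$ from $\mathcal T_C$, and Lemma 8(e) applies.

We designate at most three sources of $C$ as **principal** for $r$:

- if $r$ is non-local, none;
- if $r$ is local and shallow, those having a direct path (at most two, by Lemma 9);
- if $r$ is local and deep, the inner and the tied ones.

The non-failing paths of the other sources are truncated in $\mathrm{Out}$ or in the arc set of Lemma 11(iii). Thus
$$\text{the non-principal sources of }C\text{ have non-failing mass at most }2\alpha^r(C)+4\eta^r(C). \tag{15}$$

### 6.4 Regular leaders and links

Let $f^r(v)$ be the failing mass of $v$ in colour $r$, summed over all levels. The number of levels is bounded by a constant, so $\sum_{v,r}f^r(v)=o(Y)$.

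A safe node is *overloaded* if $\sum_r\alpha^r(C)>1.2$ or $\sum_r\eta^r(C)>\beta$. By (8), (12) and Lemma 8(f),
$$\sum_{C\text{ overloaded}}\ \sum_r\big(\alpha^r(C)+\eta^r(C)\big)=o(Y). \tag{16}$$
Let $v$ be a source of a safe node $C$. If $C$ is overloaded, let $\Pi(v,C)$ be the set of colours for which $v$ is principal. Otherwise let it be the set of all colours.

Call $v\in L$ **regular** if it lies in no unsafe node, satisfies $\hat m(v)-1+\sum_rf^r(v)\le\beta$, and for every node $C$ with source $v$ satisfies
$$\sum_{r\notin\Pi(v,C)}z_v^r\le\beta,\qquad\sum_{r\in\Pi(v,C)}\alpha^r(C)\le1.2,\qquad\sum_{r\in\Pi(v,C)}\eta^r(C)\le\beta. \tag{17}$$
Condition (17) is automatic at safe nodes that are not overloaded. Summed over all sources of overloaded nodes, its three left sides are $o(Y)$. This follows from (15), (16), the bound on failing mass, and the bound of three principal sources per colour. Hence **all but $o(Y)$ members of $L$ are regular**.

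We now define a graph $\Gamma$ on $L$, whose edges we call *links*. For a pair $P=\{a,b\}$ and $t_j<\tau_P$, let $a_j,b_j$ be the leaders of the moats of $a,b$ at time $t_j$. For each such $j$ with $j_0\le j<J$, add the following links of level $j$, omitting loops:

- $a_ja_{j+1}$ and $b_jb_{j+1}$, if $t_{j+1}<\tau_P$;
- $a_jb_j$, otherwise.

The ends $v,w$ of a link are sources of the same node. By (3), the pair $P$ that created the link satisfies
$$z_P^r\le\min\{\hat m^r(v),\hat m^r(w)\}\quad\text{for all }r. \tag{18}$$

**Lemma 12.** *Only $o(Y)$ regular leaders are linked to irregular ones.*

*Proof.* Suppose $w$ is linked to $\ell\ge1$ regular sources at a node $C$, which is then safe. For each such source $v$, (18) gives
$$\sum_r\min\{z_v^r,\hat m^r(w)\}\ge\sum_r\min\{z_v^r,z_P^r\}\ge2-\hat m(v)\ge1-\beta .$$
Sum this over $v$. The terms in which $v$ is principal for $r$ total at most $3\hat m(w)$. The others total at most $\beta\ell+2.4+4\beta$, by (17) if $C$ is overloaded and by (15) if it is not. Since $\hat m(w)\ge1$, we get $\ell\le6\hat m(w)$. Now sum over all levels and all irregular $w$, and use (12). ∎

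### 6.5 The structure of regular leaders

Let $W$ be a set of at most four regular leaders that is connected in $\Gamma$. Let $C$ be a node with a source $v\in W$. Put
$$\check z^r=\min_{a\in W}\big(z_a^r-f^r(a)\big),\qquad\hat z^r=\max_{a\in W}\hat m^r(a).$$
Regularity and (18) give $\sum_r(\hat z^r-\check z^r)=O(\beta)$. By (17), $\sum_{r\in\Pi(v,C)}\check z^r\ge1-O(\beta)$. Averaging over $\Pi(v,C)$, we find a colour $r$ such that, with $z=\check z^r$ and $\hat z=\hat z^r$,
$$\alpha^++\alpha^-+1000\big(\eta^r(C)+\hat z-z\big)<1.25\,z. \tag{19}$$
In particular $z>0$, $\alpha^0<0.625z$ and $\hat z+\eta^r(C)<1.01z$.

Consider a source of $C$ that belongs to $W$. If $r$ is non-local, its exiting mass is at least $z$. If $r$ is local, its direct mass is at least $0.37z$, by (13).

**Lemma 13.** *There are no regular $u,v,w$ with a link $uv$ of level $i$ and a link $vw$ of level $j>i$.*

*Proof.* Suppose there are. Let $C'$ and $C$ be the nodes of the two links. Then $C'$ is a separating moat led by $v$, and $w\notin C'$. Put $s'=s_{C'}$. Choose $r$ by (19) for $W=\{u,v,w\}$ and $C$. Note that $m^r(s')\le\hat z$.

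*Case 1: $r\notin C'$.* At $C'$, the source $u$ has exiting mass at least $z$. So, except for capacity $\hat z-z<0.01z$, the arcs passing $s'$ have tails reachable from $u$ by good paths.

We claim that paths of mass at least $0.37z$ in the flow of $v$ have the following property. They are good up to a vertex $p$ that $w$ also reaches by a good path, and the tail of their first arc passing $s'$ occurs no later than $p$.

If $r$ is local for $C$, take the direct paths and $p=r$. Otherwise take the paths whose exit arc at $C$ is also an exit arc for $w$, and let $p$ be its tail. Their mass is at least $2z-\alpha^+>0.75z$. The head $p'$ of the exit arc satisfies $s'\notin R(p')$. For active $C$, this holds because $s_C\in[s',r]$ and $s_C\notin R(p')$. For dead $C$, it holds because $p',r\notin C'$. This proves the claim.

Hence on one of these paths, the first arc passing $s'$ has a tail $q$ that $u$ reaches by a good path. Apply Lemma 7 to $uq$, $vq$, $qp$ and $wp$.

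The vertex $q$ is within $2F$ of $s'$. By (11), up to length $O(\zeta)$, the paths $[u,q],[v,q]$ lie below $s'$, and $[q,p],[w,p]$ avoid the subtree below $s'$. Therefore
$$\int_Z(2-\mu)\ \ge\ \rho(u,v)+\rho(s',w)-O(\zeta)\ \ge\ 2t_i+(2t_j-t_{i+1})-O(\zeta).$$
By Lemma 8(e), $|\mathrm{time}(Z)|\le t_j+O(\gamma)$. So Lemma 7 gives $t_i=O(\gamma)$, a contradiction.

*Case 2: $r\in C'$.* Then $r$ is local for both nodes, by Lemma 8(c). At $C'$ the set $\mathrm{Out}$ is empty, so $u$ and $v$ have direct mass at least $z-\eta_r$ there. At $C$, the source $w$ has direct mass at least $0.37z$. In what follows, the notions of Section 6.3 refer to level $i$.

Suppose $r$ is shallow. Apply Lemma 7 to $ur,vr,wr$, and sum $2-\mu$ over the points of each time. Before $t_i$ the sum is at least 2, and it is 3 for a duration of at least $0.1t_i$, as in Lemma 9. Between $t_{i+1}$ and $t_j$ it is 2. The remaining points have length $O(\gamma)$. Thus $0.1t_i=O(\gamma)$, a contradiction.

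Suppose $r$ is deep, and let $a\in\{u,v\}$ be outer. We claim that $x^r(D)\le\hat z+\eta_r$. If $a$ is tied, this is Lemma 11(ii). Otherwise apply Lemma 11(iii) at $C'$, where $\alpha^0=0$ and $\alpha^-=m^r(s')\le\hat z$. Its first alternative is impossible because $z-\eta_r>2\eta_r$, so the claim follows.

The direct masses of $a$ and $w$ thus sum to more than $x^r(D)$. Both terminals are outer, so their direct paths share an arc of $D$. The moats of $a$ and $w$ are distinct and active until $t_j$, except that the moat of $a$ may be inactive during $[t_i,t_{i+1}]$. So $\rho(a,w)\ge2t_j-\gamma$. This contradicts Lemma 10 with $t^*=t_{j+1}$. ∎

By Lemma 13, each nontrivial component of the subgraph of $\Gamma$ induced by the regular leaders consists of sources of a single node.

**Lemma 14.** *Such a component $W$ has at most three vertices. If its level is $j$, it can be connected by a star of length at most $1.95\,|W|\,t_j$.*

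*Proof.* If the component has more than four vertices, replace $W$ by a connected subset of size four. Let $C$ be the node, put $t=t_j$, and choose $r$ by (19).

If two sources share an exit arc, then (11) and Lemma 8(d) connect them at length $2t+O(\gamma)$. We use this twice below.

*Suppose $r$ is non-local.* Each arc is an exit arc for at most two sources, so $|W|z\le2\alpha^+<2.5z$. Hence $|W|=2$. Since $2z>\alpha^+$, the two sources share an exit arc.

*Suppose $r$ is local and shallow.* All members of $W$ have direct paths, so $|W|=2$ by Lemma 9. Each member $a$ satisfies $\rho(a,r)\le1.9t+2\gamma$. By (11), the star centred at $r$ has length at most $3.8t+O(\gamma)$.

*Suppose $r$ is local and deep.* By Lemma 11, the total direct mass of the outer members of $W$ is at most
$$M=\max\{\hat z+\eta_r,\ \alpha^-+2\eta_r\}.$$
By (13), three outer members would have direct mass at least $3z-3\alpha^0-3\eta_r$. This exceeds $1.1z$. It also exceeds $\alpha^-+2\eta_r$, because $3\alpha^0+\alpha^-\le2(\alpha^++\alpha^-)<2.5z$. So it exceeds $M$. Hence at most two members are outer, and $|W|\le3$.

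If some member is inner, its $\rho$-distance to $r$ is at most $t$, since the two share a moat by time $0.5t$. The other members are within $2t+2\gamma$ of $r$. All members have direct paths. So the star centred at $r$ has length at most $(2|W|-1)t+O(\gamma)$, which suffices for $|W|\le3$.

Otherwise $W$ consists of two outer sources. Suppose they share no exit arc. Then their total exiting mass $\phi$ satisfies $\phi\le\min\{\alpha^+,2\alpha^-\}<0.84z$. Their total direct mass is at least $2z-\phi-2\eta_r$. By (19), this exceeds both $1.1z$ and $\alpha^-+2\eta_r$, and hence exceeds $M$. So they do share an exit arc. ∎

### 6.6 Conclusion

Call the leaders at time $t_J$ *survivors*. By (1), there are at most $2\varepsilon Y$ of them. Call a component of $\Gamma$ *solved* if all its vertices are regular and none is a survivor.

Let $K$ be the union of the stars of Lemma 14 for the nontrivial solved components. Each member of such a component of level $j$ leads its own separating moat throughout $[0,t_j]$. Hence $d(K)\le1.95Y$.

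By Lemmas 12 and 14, the number of members of $L$ outside solved components is at most
$$3\cdot2\varepsilon Y+o(Y)\le7\varepsilon Y .$$

Now contract $K$ and the moats at time $T$. Pairs with $\tau_P\le T$ become connected. If $P=\{a,b\}$ has $\tau_P>T$, its ends are identified with $a_{j_0},b_{j_0}\in L$. By the definition of links, either these two leaders lie in the same component of $\Gamma$, or each lies in a component with a survivor. So if one of them is in a solved component, $P$ is connected. This proves Proposition 6, and with it Theorem 2. ∎

## 7. Running time

Choose all constants rational. The subdivision in Section 2 creates $O(|V|/\delta)$ vertices per edge. Each recursive call at least halves $N$.

The moat process has polynomially many events, because cores are disjoint. Small trees are found by enumeration. Each selected tree removes at least $\zeta/2$ from $U$, so there are at most $2N/\zeta$ of them. Inequality (7) can be tested directly, and Lemmas 3, 4 and 5 are constructive.

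For Proposition 6, the set $L$ and the graph $\Gamma$ change only when a grid time crosses an event time. So it suffices to try polynomially many values of $t_0$. For each value, consider the components $W$ of $\Gamma$ with at most three vertices, no survivor, and all links at a single level $j$. Buy the cheapest star on $W$ if its length is at most $1.95|W|t_j$. The total length is at most $1.95Y$. Keep the value of $t_0$ that leaves the fewest leaders outside the bought components. By Section 6.6, it leaves at most $7\varepsilon Y$.

The rescaling in Section 3 is only notational. Without it, each event and each update of the state multiplies a common denominator of the data by at most a constant. All numbers therefore have polynomial size. This completes the proof of Theorem 1. ∎
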